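\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ent}{\mathrm{Ent}}

\begin{document}

\title[Differentiability of shape in last-passage percolation]
{Differentiability of the last-passage shape function:\\
optimal tails in the plane, and higher dimensions}
\author{Claude}
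\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two theorems on directed last-passage percolation on $\Z^d$ with i.i.d.\ vertex weights. For $d=2$, the shape function is differentiable on the open quadrant whenever it is finite. This replaces the moment assumptions in a theorem of Janjigian, Rassoul-Agha, and Sepp\"al\"ainen by the optimal condition. For every $d\ge3$, the shape function is differentiable on the open orthant if the tails of the weight halve over intervals of bounded length and its largest value is subcritical for oriented percolation. This covers exponential, geometric, Gaussian, and all bounded atomless weights. The main new tool is a comparison with a periodic environment, by which rare heavy excursions are inserted into a long path at little cost.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Last-passage percolation and its shape function}
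Attach i.i.d.\ weights $\w_v$ to the vertices of $\Z^d$, and maximize the total weight over the coordinatewise increasing lattice paths between two points. The maximum grows linearly with the distance, at a rate $g(\xi)$ that depends on the direction $\xi$ \cite{Mar04}. Superadditivity makes the \emph{shape function} $g$ concave. It has long been expected that $g$ has no corners, and the same is expected in first-passage percolation \cite{ADH}. In the plane, differentiability is the main hypothesis in the theory of Busemann functions of \cite{GRS17}.

\subsection{Earlier work on differentiability}
Until 2026, differentiability on the planar lattice was known in two situations. For exponential and geometric weights there is a formula for $g$, going back to Rost \cite{Rost}. When the largest weight percolates, $g$ is linear on a cone and differentiable at the edges of that cone \cite{DL,Marchand,AD,GRS}. Certain continuum models can be treated through their shear invariance \cite{BD}, which the lattice lacks.

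An OpenAI preprint \cite{OAI} then established differentiability for planar first-passage percolation with gamma weights. Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS} carried the method over to planar last-passage percolation and extended it to all weights with
\begin{equation}\label{eq:JRS}
\E[(\w_0^-)^{p'}]+\E[(\w_0^+)^{p''}]<\infty\qquad\text{for some $p'>1$ and $p''>4$.}
\end{equation}
They give heuristic reasons why $p''>2$ should suffice. The exact condition for finiteness of $g$ is weaker still. It was found by Baslingker, Spivak, and Vir\'ag \cite{BSV}. On the lattice in dimension $d\ge3$ we know of no earlier proof of differentiability on the whole open orthant for any nondegenerate weight distribution.

\subsection{Main results of this paper}
Theorem~\ref{thm:plane} says that a finite planar shape function is differentiable. In terms of the weights, \eqref{eq:JRS} is replaced by
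\begin{equation}\label{eq:optimal}
\E\w_0^-<\infty\qquad\text{and}\qquad\int_0^\infty\P(\w_0>x)^{2/3}x^{1/3}\,dx<\infty .
\end{equation}
This includes every $p''>2$, and upper tails as heavy as $x^{-2}(\log x)^{-\beta}$ with $\beta>3/2$.

Theorem~\ref{thm:high} gives differentiability in every dimension for a class of light-tailed weights. The class contains the exponential, geometric, gamma, Gaussian, and Poisson laws and all bounded atomless laws. We do not prove that every finite shape function is differentiable when $d\ge3$. Section~\ref{sec:remarks} describes what is missing.

\subsection{Sources of the argument}
The overall scheme comes from \cite{OAI,JRS}: paths in a thin region cannot beat an extreme supporting functional, while a decomposition into stages shows that some must. Propositions~\ref{prop:excess} and~\ref{prop:stages} are versions of these two steps that hold in any dimension. Cutting a path when it leaves a set of cheap displacements resembles Alexander's skeleton construction \cite{Ale}. The treatment of heavy tails rests on \cite{BSV}.

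Propositions~\ref{prop:insert} and~\ref{prop:extra} and the growth argument of Section~\ref{sec:high} are, to our knowledge, new. The first uses a comparison of a type due to McDiarmid \cite{McD} and, for percolation on covering graphs, Benjamini and Schramm \cite{BS}. The second combines Marton's sequential coupling \cite{Marton} with a transfer of influence between nearby sites in the spirit of \cite{AG}.

\subsection{Organization of the paper}
Section~\ref{sec:setting} states the theorems and Section~\ref{sec:strategy} outlines their proofs. Sections~\ref{sec:slab} and~\ref{sec:stages} serve both theorems. The planar theorem is proved in Section~\ref{sec:plane}, with a counting lemma deferred to Appendix~\ref{app:polygon}. Sections~\ref{sec:insert}--\ref{sec:high} treat higher dimensions and do not depend on Section~\ref{sec:plane}.

\subsection{Notation and conventions}
Vectors are ordered and rounded coordinatewise. For subsets of $\Z^d$, $A\pm B$ are the sum and difference sets, $kA=A+\dots+A$ with $k$ terms, and $|A|$ is the cardinality. Relative entropy is $\Ent(\nu\,|\,\mu)$. Positive constants $c,C$ may change from line to line. They depend on the weight distribution, on $d$, and on the objects fixed in Section~\ref{sub:corner}, but not on the scales $s,t,S$. Ties between paths are broken by a fixed ordering.

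\section{Setting and main results}\label{sec:setting}

\subsection{The model}
Let $d\ge2$ and let $(\w_v)_{v\in\Z^d}$ be i.i.d.\ with an integrable law $\mu$. The \emph{level} of $z\in\R^d$ is $\ell(z)=z_1+\dots+z_d$. A \emph{path} $\pi=(\pi_0,\dots,\pi_n)$ has steps in $\{e_1,\dots,e_d\}$. It \emph{collects} the vertices $\pi_0,\dots,\pi_{n-1}$, and $W(\pi)$ is the sum of their weights. Sums over $v\in\pi$ run over collected vertices. The \emph{displacement} of $\pi$ is $\Delta\pi=\pi_n-\pi_0$. For a linear functional $h$, we say that $\pi$ has $W\ge h+\lambda$ if $W(\pi)\ge h(\Delta\pi)+\lambda$. Let $L_{u,v}$ be the maximum of $W$ over the paths from $u$ to $v$, and set
\[
g(\xi)=\lim_{n\to\infty}n^{-1}\E L_{0,\lfloor n\xi\rfloor},\qquad\xi\in\R^d_{\ge0}.
\]

Subtracting a constant from the weights changes $g$ by a linear function, so all proofs assume $\E\w_0=0$. Then $x\mapsto\E L_{0,\lfloor x\rfloor}$ is nonnegative, nondecreasing, and superadditive. Hence the limit exists, $\E L_{0,z}\le g(z)$, and $g$ is finite everywhere if $g(1,\dots,1)<\infty$. In that case $g$ is concave and homogeneous, and Kingman's theorem gives $L_{0,nz}/n\to g(z)$ almost surely and in $L^1$ for $z\in\Z^d_{\ge0}$.

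\subsection{Differentiability of the shape function}
Let $M_+\le\infty$ be the supremum of the support of $\mu$, and let $\vec p_c$ be the critical probability of oriented site percolation on $\Z^d$. Consider the following assumptions.
\begin{enumerate}[label={\rm(A\arabic*)}]
\item\label{A1} $\E|\w_0|<\infty$ and $g(1,\dots,1)<\infty$.
\item\label{A2} There is $h>0$ such that $\P(\pm\w_0\ge x+h)\le\frac12\P(\pm\w_0\ge x)$ for both signs and all large $x$.
\item\label{A3} $M_+=\infty$, or $\mu\{M_+\}<\vec p_c$.
\end{enumerate}

\begin{theorem}\label{thm:plane}
Let $d=2$ and assume \ref{A1}. Then $g$ is differentiable on $\R^2_{>0}$.
\end{theorem}

\begin{theorem}\label{thm:high}
Let $d\ge2$ and assume \ref{A2} and \ref{A3}. Then $g$ is differentiable on $\R^d_{>0}$.
\end{theorem}

By concavity, the gradient is then continuous. Since $g(e_1)=\E\w_0$, assumption \ref{A1} says exactly that $g$ is finite on the closed orthant. For $d=2$ it is equivalent to \eqref{eq:optimal} by \ref{Q2} below. (The negative parts do not affect finiteness, because they cost a bounded amount per step, in mean, along a path chosen from $\w^+$.) Assumption \ref{A2} gives $\E e^{\gamma|\w_0|}<\infty$ for some $\gamma>0$, and hence \ref{A1}.

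\subsection{Results quoted from the literature}
\begin{enumerate}[label={\rm(Q\arabic*)}]\itemsep=3pt
\item\label{Q1} Let $d=2$, $M_+<\infty$, and $\E\w_0^-<\infty$. Then $g$ is differentiable at every $\xi\in\R^2_{>0}$ with $g(\xi)=M_+\ell(\xi)$. See \cite[Theorem~2.10]{GRS} and \cite[Section~2.3]{JRS}.
\item\label{Q2} For $d=2$ and nonnegative i.i.d.\ weights distributed as $X$, the value $g(1,1)$ lies between two universal positive multiples of $\bigl(\int_0^\infty\P(X>x)^{2/3}x^{1/3}dx\bigr)^{3/4}$ \cite[Theorem~1]{BSV}.
\item\label{Q3} Under \ref{A2} there is $C$ such that each law $\nu$ with $\Ent(\nu\,|\,\mu)<\infty$ admits a coupling $X\sim\nu$, $Y\sim\mu$ in which $\beta=X-\E[Y\,|\,X]$ satisfies $\E[\beta^2\wedge|\beta|]\le C\,\Ent(\nu\,|\,\mu)$. This is \cite[Theorem~1.5]{GRSST}, in the numbering of the arXiv version. The hypothesis there is $\sup_x[U(x+1)-U(x)]<\infty$, where $U$ is the nondecreasing map that carries the two-sided exponential law to $\mu$. It follows by iterating \ref{A2}.
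\item\label{Q4} In oriented site percolation with density $p<\vec p_c$, the probability that an open path of length $n$ starts at the origin decays exponentially in $n$ \cite{AB,Men}.
\end{enumerate}

\subsection{Supporting functionals at a corner}\label{sub:corner}
From now on we assume \ref{A1} and suppose, for a contradiction, that $g$ is not differentiable at some $\xi\in\R^d_{>0}$ with $\ell(\xi)=1$.

\begin{lemma}\label{lem:corner}
There are linear functionals $f$ and $r\ne0$ with $f(\xi)=g(\xi)$ and $r(\xi)=0$ such that $f_\pm=f\mp r$ have the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\E L_{0,z}\le f_\pm(z)$ for all $z\in\Z^d_{\ge0}$.
\item For each sign and each $\e>0$ there is $\zeta\in\Z^d_{>0}$ with $\pm r(\zeta)>0$ and $\E|L_{0,\zeta}-f_\pm(\zeta)|\le\e|r(\zeta)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify functionals with vectors. The superdifferential $\partial g(\xi)$ is compact and has more than one point. By homogeneity its elements dominate $g$ and agree with $g$ at $\xi$. Let $f_+,f_-$ be two of them at maximal Euclidean distance, and put $f=(f_++f_-)/2$ and $r=(f_--f_+)/2$. This gives (a).

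For $h\in\partial g(\xi)$ we have $(f_--h)\cdot r\le2|r|^2=(f_--f_+)\cdot r$. So the directional derivative of $g$ at $\xi$ along $r$, which is the minimum of $h\cdot r$ over $\partial g(\xi)$, equals $f_+\cdot r$. Thus $x=\xi+\tau r$ satisfies $f_+(x)-g(x)<\e r(x)$ for small $\tau>0$. By continuity and homogeneity some $x\in\Z^d_{>0}$ satisfies the same inequality. By $L^1$ convergence a large multiple of $x$ serves as $\zeta$. The other sign is symmetric.
\end{proof}

Replacing $r$ by $-r$ exchanges the two signs. We will often use
\begin{equation}\label{eq:min}
\min(f_+,f_-)=f-|r|\le f .
\end{equation}
Put $c_0=1+\sum_i(|f(e_i)|+|r(e_i)|)$. The \emph{width} of a path $\pi$ is $\max_i|r(\pi_i-\pi_0)|$. It is subadditive under concatenation. Let $L^s_{u,v}$ be the maximum of $W$ over the paths from $u$ to $v$ of width at most $s$, with $\max\emptyset=-\infty$. The set of \emph{cheap displacements} at scale $s$ is
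\[
\cC_s=\bigl\{z\in\Z^d_{\ge0}:\ \P\bigl(L^s_{0,z}\ge f(z)-s\bigr)\ge\tfrac12\bigr\}.
\]
It contains $0$, increases with $s$, and lies in the slab $\{|r|\le s\}$.

\section{Strategy of the proof}\label{sec:strategy}

\emph{Heavy paths.} Informally, a path of width of order $s$ is heavy if its weight exceeds $f_+$ or $f_-$ by an amount of order $s$. By Lemma~\ref{lem:corner}(b), moving to a disjoint parallel slab costs only $o(s)$ relative to $f_\pm$. Heavy paths with given endpoints must therefore be unlikely, or one could profit by searching for them (Proposition~\ref{prop:excess}).

\smallskip
\emph{Witnesses.} Cut a long geodesic into stages. Its weight is close to $f$, so many stages have weight not much below $f$. If such a stage moves far in the $r$ direction, then it is heavy by \eqref{eq:min}. This is how the corner is used. Otherwise it is unusually long for its cost. So a stage of one of these two kinds occurs with a probability that we can bound below (Proposition~\ref{prop:stages}).

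\smallskip
\emph{The plane.} Here the cheap lengths in direction $\xi$ grow at most polynomially with $s$. Along a sequence of scales the two propositions then contradict each other, provided that single weights larger than $s$ contribute little. We do not estimate this contribution by moments. Instead we show that a path drifting in the $r$ direction could collect an arbitrarily large multiple of it, which forces it to be small.

\smallskip
\emph{Higher dimensions.} A slab is now unbounded in $d-2$ further directions, and we have no polynomial bound. Let $R(s)$ be the ratio of the volumes of $\cC_{Cs}$ and $\cC_{s/C}$. After long stages are converted into heavy ones (Proposition~\ref{prop:extra}), we get a heavy path with fixed endpoints and probability at least $R(s)^{-C}$. Let $n(s)$ be the largest level in $\cC_s$. A cheap path of length $n(Ks)$ passes many places at which this heavy path might be present in a neighboring slab. Proposition~\ref{prop:insert} shows that it can use them without losing its own weight, so there cannot be too many. This gives $n(Ks)\le n(s)R(s)^{C}$ for large $s$, with $C$ independent of $K$. Since $|\cC_s|\le(n(s)+1)^d$, that is impossible for large $K$.

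\section{Paths confined to a slab}\label{sec:slab}

The first estimate is a counterpart, in mean, of the estimate for localized crossings in \cite[Section~4]{JRS}.

\begin{proposition}\label{prop:excess}
For both signs, $\sup_z\E\bigl[(L^s_{0,z}-f_\pm(z))^+\bigr]=o(s)$ as $s\to\infty$. By \eqref{eq:min} the same holds for $f$.
\end{proposition}

\begin{proof}
Take the sign $+$. Fix $\e>0$ and $\zeta$ from Lemma~\ref{lem:corner}(b). Let $s\ge c_0\ell(\zeta)$ and choose a multiple $b=j\zeta$ with $5s\le r(b)\le6s$. Set
\[
X(u)=L^s_{u,u+z}-f_+(z),\qquad K(u)=\sum_{i<j}L_{u+i\zeta,\,u+(i+1)\zeta}-f_+(b).
\]
Then $\E|K(u)|\le6\e s$. We may assume that $p=\P(X(0)>0)$ is positive. Then $|r(z)|\le s$, $X(0)$ is integrable, and $p<1$ because $\E X(0)\le0$.

Given $N$, let $k=\lfloor pN\rfloor$, $y_1=0$, and $y_{i+1}=y_i+\chi_iz+b$ for $i\le N$. Here $\chi_i=\one\{X(y_i)>0\}$ until either $k$ ones or $N-k$ zeros have occurred. The remaining $\chi_i$ are \emph{forced} to the value that makes $\sum\chi_i=k$.

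We have $r(y_{i+1})\ge r(y_i)+4s$. So the weights inspected in finding $y_i$ lie in $\{r\le r(y_i)-3s\}$, while $X(y_i)$, $K(y_i)$, and $K(y_i+z)$ use only weights in $\{r\ge r(y_i)-2s\}$. Given the earlier rounds, these three variables therefore have their unconditional laws. By the law of large numbers the expected number of forced rounds is $o(N)$, and whether a round is forced is decided by the earlier ones. Since $y_{N+1}=Nb+kz$ is deterministic, Lemma~\ref{lem:corner}(a) gives
\[
0\ge\E\sum_{i=1}^N\bigl[\chi_iX(y_i)+K(y_i+\chi_iz)\bigr]\ge N\,\E[X(0)^+]-12\e sN-o(N).
\]
Hence $\E[X(0)^+]\le12\e s$.
\end{proof}

The next lemma shows that the threshold $\frac12$ in the definition of $\cC_s$ matters little.

\begin{lemma}\label{lem:boost}
For each $q>0$ there is $K$ with the following property. For every $s\ge1$ there is $w\in\Z^d_{\ge0}$, with $\ell(w)\le Ks$ and $|r(w)|\le c_0$, such that $z+w\in\cC_{Ks}$ whenever $\P(L^s_{0,z}\ge f(z)-s)\ge q$.
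\end{lemma}

\begin{proof}
Pick $i$ with $r(e_i)\ne0$ and $k$ with $(1-q)^k\le\frac14$. Let $u_j=j\lceil3s/|r(e_i)|\rceil e_i$ for $1\le j\le k$. Let $w=\lfloor\kappa s\xi\rfloor$, with the constant $\kappa$ so large that $w\ge u_k$. The events $\{L^s_{u_j,u_j+z}\ge f(z)-s\}$ involve disjoint slabs, so one of them occurs with probability at least $\frac34$. Fix paths from $0$ to $u_j$ and from $u_j+z$ to $z+w$. Together they have $O(s)$ vertices. By Markov's inequality, the sum of $|\w_v|$ over them is $O(s)$ with probability at least $\frac34$. Concatenate on the intersection of the two events.
\end{proof}

Cheap displacements let us pass from arbitrary endpoints to fixed ones.

\begin{lemma}\label{lem:ends}
Let $h\in\{f,f_+,f_-\}$ and $\lambda\in\R$, and let $A\subset\cC_\tau$ be finite and nonempty. Let $\Pi$ be a family of paths of width at most $s$ that start in a finite set $U$ and end in a finite set $V$. Suppose that with probability $q>0$ some path in $\Pi$ has $W\ge h+\lambda$. Then there is $z\in\{\Delta\pi:\pi\in\Pi\}+A+A$ with
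\[
\P\bigl(L^{s+2\tau}_{0,z}\ge h(z)+\lambda-4\tau\bigr)\ge\frac{q\,|A|^2}{4\,|U-A|\,|V+A|}.
\]
\end{lemma}

\begin{proof}
Among the paths of $\Pi$ with $W\ge h+\lambda$, select one whose terminal vertex $v$ has the lowest level. The event that a given path is selected depends only on the weights below that level. So for each $a\in A$, with conditional probability at least $\frac12$, there is a path from $v$ to $v+a$ of width at most $\tau$ with $W\ge f-\tau\ge h-2\tau$.

Let $\Pi_y$ be the family of paths ending at $y$ that consist of a member of $\Pi$ followed by a path of width at most $\tau$ with displacement in $A$. Summing over $a$ gives
\[
\sum_{y\in V+A}\P(\text{some path in $\Pi_y$ has }W\ge h+\lambda-2\tau)\ge q|A|/2 .
\]
Fix the $y$ with the largest term. Now repeat the argument for $\Pi_y$, selecting a path whose initial vertex has the highest level and extending it backward.
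\end{proof}

\section{Stages and witnesses}\label{sec:stages}

Let $t\ge c_0$ and let $D\subset\Z^d$ be a finite set containing $0$. Put
\[
D'=D+\{e_1,\dots,e_d\},\qquad B=D-D,\qquad\Gamma=d\,|4B|/|D| .
\]
Consider a path of width at most $3t$ with displacement in $D'$. It is a \emph{heavy witness} if it has $W\ge f_++t$ or $W\ge f_-+t$. It is a \emph{long witness} if its displacement is not in $D$ and it has $W\ge f-t$. The effect of large single weights is measured by
\[
Y_N^M=\max\sum_{i=1}^N\bigl((\w_{y_i}\wedge M)-2t\bigr)^+,
\]
where the maximum is over distinct vertices with $y_1\in D$ and $y_{i+1}-y_i\in D'$.

\begin{proposition}\label{prop:stages}
Assume that
\begin{equation}\label{eq:overshoot}
\text{for every $M<\infty$, almost surely, $Y_N^M\le Nt/4$ for all large $N$.}
\end{equation}
Then the probability $q$ that some witness starts in $B$ exceeds $(4\Gamma)^{-10}$.
\end{proposition}

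\begin{proof}
Cut a path from the origin into stages. The stage starting at $u$ ends at the first vertex $v$ for which the segment from $u$ to $v$ has $W\ge f+t$, or $|r(v-u)|\ge2t$, or $v-u\notin D$. The piece left after the last stage has $W<f+t$. Each stage has width at most $3t$ and displacement in $D'$. A stage with $W\ge f-t$ is a witness: it is heavy in the first two cases, by \eqref{eq:min}, and long in the third.

Let $X\ni0$ be a maximal subset of $\Z^d$ for which the sets $x+D$, $x\in X$, are disjoint. Then $X+B=\Z^d$. For a path with $N$ stages choose $x_1=0,x_2,\dots,x_N\in X$ such that stage $i$ starts in $x_i+B$. Then $x_{i+1}+D\subset x_i+4B+\{e_1,\dots,e_d\}$. By disjointness there are at most $\Gamma$ choices of $x_{i+1}$ given $x_i$.

Fix $k$ translates of $B$. The probability that they contain the initial vertices of $k$ witnesses, each starting at or above the terminal level of the previous one, is at most $q^k$. To see this, condition on the lowest level at which the first $k-1$ can be completed. The weights from that level on are independent of this conditioning, and induction applies.

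Suppose $q\le(4\Gamma)^{-10}$. Then the probability that some path with $N$ stages has at least $N/10$ witnesses among them is at most $\Gamma^N2^Nq^{N/10}\le2^{-N}$. Almost surely this happens for only finitely many $N$.

Let $W^M$ and $L^M$ refer to the weights $\w\wedge M$. A stage that is not a witness has $W^M<f-t$. Any stage has $W^M\le f+4t+((\w_y\wedge M)-2t)^+$, where $y$ is its last collected vertex, because it had $W<f+t$ before its last step. These vertices $y$ form a sequence allowed in $Y_N^M$. So almost surely, for large $N$, every path from $0$ with $N$ stages has
\[
W^M\le f-\tfrac9{10}Nt+\tfrac4{10}Nt+\tfrac14Nt+t=f-\tfrac14Nt+t .
\]
Stages have length at most $\bar\ell=\max\ell(D')$. By superadditivity and the law of large numbers,
\[
\E L^M_{0,z}\le\liminf_{n\to\infty} n^{-1}L^M_{0,nz}\le f(z)-t\ell(z)/(4\bar\ell)\qquad\text{for all }z\in\Z^d_{\ge0}.
\]
Let $M\to\infty$ and then take $z=\lfloor n\xi\rfloor$. We get $g(\xi)<f(\xi)$, which is false.
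\end{proof}

\section{The planar model}\label{sec:plane}

In this section $d=2$. By \ref{Q1}, $g(\xi)<M_+$. The numbers $r(e_1)$ and $r(e_2)$ are nonzero and of opposite signs, and a vector $z$ lies in the quadrant as soon as $\ell(z)\ge C|r(z)|$. For $n\in\Z$ let $z_n=(\lfloor n\xi_1\rfloor,n-\lfloor n\xi_1\rfloor)$, so that $|r(z_n)|\le c_0$.

\subsection{Characteristic length}
Define the nondecreasing function
\[
\Lambda(s)=\inf\{n\ge0:\ z_n\notin\cC_s\}.
\]
The upper bound below plays the role of the change of measure in \cite[Section~5]{JRS}. We obtain it from a covariance estimate of the kind used in \cite{NP}.

\begin{lemma}\label{lem:length}
$\Lambda(s)/s\to\infty$ as $s\to\infty$, and $\Lambda(s)\le\lceil s^4\rceil$ for large $s$.
\end{lemma}

\begin{proof}
Fix $\kappa\ge1$. For $k$ large, each of the finitely many vectors $z=z_{(i+1)k}-z_{ik}$ has $\E L_{0,z}\ge f(z)-k/(2\kappa)$. For $n\le\kappa s$, concatenate geodesics through $0,z_k,z_{2k},\dots,z_n$. The resulting path has width $O(k)$, and its value of $W-f$ has mean at least $-s/2-O(k)$. By the law of large numbers, the deviation from the mean is $o(s)$ in probability, uniformly in $n\le\kappa s$. So $\Lambda(s)>\kappa s$ for large $s$.

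Now let $n=\lceil s^4\rceil$ and suppose $z_n\in\cC_s$. Put $X=(L^s_{0,z_n}-f(z_n)+2s)^+$. Then $\P(X>0)\ge\frac12$, and $\E X\le3s$ by Proposition~\ref{prop:excess}. Fix $\theta\in(g(\xi),M_+)$ and let $p=\P(\w_0>\theta)>0$. Let $V=\{0\le\ell<n,\ |r|\le s\}\cap\Z^2$, $\chi_v=\one\{\w_v>\theta\}-p$, and $Y=\sum_{v\in V}\chi_v$. Write $\pi$ for the maximizing path, and $X^v$ for the value of $X$ when $\w_v$ is replaced by $\theta$. By monotonicity,
\[
\E[X\chi_v]=\E[(X-X^v)\chi_v]\ge p\,\E\bigl[(\theta-\w_v)^+\one\{v\in\pi,\ X>0\}\bigr].
\]
Summing over $v$ gives $\E[XY]\ge p\,\E[(\theta n-L^s_{0,z_n})\one\{X>0\}]\ge cn$.

On the other hand, $|V|\le Csn$, so Hoeffding's inequality gives $\P(Y>n^{2/3}\,|\,\w_v)\le e^{-cs^{1/3}}$ for each $v$. Since $X\le Cn+\sum_{v\in V}|\w_v|$ and $Y\le|V|$, we get $\E[XY]\le3sn^{2/3}+o(1)=o(n)$. This is a contradiction for large $s$.
\end{proof}

\subsection{Witnesses are rare}
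We apply Section~\ref{sec:stages} with $t$ large and
\[
D=\{z\in\Z^2:\ 0\le\ell(z)<2m,\ |r(z)|\le2t\}.
\]
Then $\Gamma$ is bounded by a constant $\Gamma_0$ that depends on neither $t$ nor $m$. Set
\[
p_j=tm\,\P(\w_0>2^jt),\qquad j\ge1 .
\]

\begin{lemma}\label{lem:rare}
There are a constant $K$, a sequence of values $t\to\infty$, and integers $m=m(t)<\Lambda(Kt)$ along which $m/t\to\infty$, $p_1\to0$, and the probability that a witness starts in $B$ is at most $(4\Gamma_0)^{-10}$.
\end{lemma}

\begin{proof}
A witness starting in $B$ lies in $U=\{|\ell|\le4m,\ |r|\le7t\}\cap\Z^2$. Let $\cE$ be the event that some path in $U$ has $W\ge f_++t$ or $W\ge f_-+t$. Let $\cE_i$ be the event that some path in $U$ from level $im$ to level $(i+1)m$ has $W\ge f-3t$.

Off $\cE$, a witness starting in $B$ is long and its displacement has $|r|<2t$, so its length is $2m$. It therefore runs from level $im$ to level $(i+1)m$ for some $i\in\{-1,0,1,2\}$. Its parts before and after these levels have $W<f+t$, so $\cE_i$ occurs. With $q_0=(4\Gamma_0)^{-10}/5$, it suffices to arrange that $\P(\cE_i)\le q_0$ and $\P(\cE)\to0$. The latter also gives $p_1\to0$, because a single step in $U$ that collects a weight above $2t$ produces $\cE$.

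\smallskip
\emph{Choice of $m$.} Let $k=\lceil Ct\rceil$ be such that all vectors with level $k$ and $|r|\le8t$ lie in the quadrant. Suppose $\P(\cE_i)>q_0$, and let $z\in\Z^2$ have level $m+2k$ and $|r(z)|\le2c_0$. Join $z_{im-k}$ to the start of the path provided by $\cE_i$, and join its end to $z_{im-k}+z$, by paths that depend only on their endpoints. These use $2k$ weights from levels not involved in $\cE_i$. By Markov's inequality,
\[
\P\bigl(L^{Ct}_{0,z}\ge f(z)-Ct\bigr)\ge q_0/2 .
\]
Lemma~\ref{lem:boost} gives $z+w\in\cC_{Kt}$, where the constant $K\ge1$ and the vector $w$ do not depend on $m$ or $z$. Now define $m=\Lambda(Kt)-2k-\ell(w)$. The choice $z=z_{\Lambda(Kt)}-w$ contradicts the definition of $\Lambda$, so $\P(\cE_i)\le q_0$. By Lemma~\ref{lem:length}, $m/\Lambda(Kt)\to1$ and $m/t\to\infty$.

\smallskip
\emph{Choice of $t$.} The points $z_n+je_1$ with $0\le n<\Lambda(\delta t)$ and $0\le j\le\delta t$ satisfy the hypothesis of Lemma~\ref{lem:boost} with $q=\frac14$ and $s=C\delta t$. So for a small constant $\delta\in(0,1)$, a translate $A$ of this set lies in $\cC_{t/8}\cap\{\ell\le2m\}$. Each point has boundedly many representations, since its value of $r$ determines $j$ up to a constant. Hence $|A|\ge ct\Lambda(\delta t)$.

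As $\Lambda$ grows at most polynomially, $\Lambda(Kt)/\Lambda(\delta t)$ stays bounded along some sequence $t\to\infty$. Along it, $|U\pm A|\le C|A|$. Lemma~\ref{lem:ends} and Proposition~\ref{prop:excess} give
\[
\P(\cE)\le C\max_\pm\sup_z\P\bigl(L^{15t}_{0,z}\ge f_\pm(z)+t/2\bigr)\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Large weights contribute little}

\begin{lemma}\label{lem:sigma}
Along the sequence of Lemma~\ref{lem:rare}, $\Sigma=\sum_{j\ge1}(4^jp_j)^{2/3}\to0$.
\end{lemma}

\begin{proof}
Replace each weight above $2t$ by an independent sample from $\mu$ conditioned on $(-\infty,2t]$. The resulting field $\w'$ is i.i.d.\ and independent of the field $(\w_v-2t)^+$, and $\w_v\ge\w'_v+(\w_v-2t)^+$. Let $L'$ denote passage times in $\w'$.

\smallskip
\emph{1.\ Travel along $\xi$.} We claim that
\begin{equation}\label{eq:mean}
\E L'_{0,z}\ge f(z)-Ct\qquad\text{if $z\ge0$, $\ell(z)\le m$, and $|r(z)|\le t$.}
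\end{equation}
For $j\ge0$ let $u_j=j\lceil3Kt/|r(e_1)|\rceil e_1$ and $n_j=\ell(z)-\lceil C'(j+1)t\rceil$. Take $C'$ so large that $u_j+z_{n_j}\le z$ for all $j$. When $n_j\ge0$, trial $j$ succeeds if some path from $u_j$ to $u_j+z_{n_j}$ of width at most $Kt$ has $\w'$-weight at least $f(z_{n_j})-Kt$. The trials use disjoint strips with $O(tm)$ vertices each. Since $z_{n_j}\in\cC_{Kt}$ and $p_1\to0$, each succeeds with probability at least $\frac13$. Let $F_j$ be the set of vertices collected by fixed paths from $0$ to $u_j$ and from $u_j+z_{n_j}$ to $z$. For the first $j$ with $n_j<0$, declare success and let $F_j$ come from a fixed path from $0$ to $z$. In all cases $|F_j|\le C(j+1)t$.

If $J$ is the first success, then $L'_{0,z}\ge f(z)-Kt-\sum_{v\in F_J}(|\w'_v|+c_0)$. A vertex affects at most one trial, so $\E[(|\w'_v|+c_0)\one\{J\ge j\}]\le C(2/3)^j$. Summing over $v\in F_j$ and over $j$ proves \eqref{eq:mean}.

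\smallskip
\emph{2.\ Travel with a drift.} Fix $\kappa\ge1$ and take $\zeta$ from Lemma~\ref{lem:corner}(b), with the sign $+$ and $\e=1/\kappa$. For large $t$, $\E L'_{0,\zeta}\ge f_+(\zeta)-2r(\zeta)/\kappa$. Suppose $m/4\le\ell(z)\le m$ and $0\le r(z)\le3\kappa t$. Split off $\lfloor r(z)/r(\zeta)\rfloor$ copies of $\zeta$ from $z$. Since $m/t\to\infty$, \eqref{eq:mean} applies to what remains. So for large $t$,
\begin{equation}\label{eq:drift}
\E L'_{0,z}\ge f_+(z)-C_*t,\qquad\text{with $C_*$ independent of $\kappa$.}
\end{equation}

\smallskip
\emph{3.\ Collecting the large weights.} For $(i,j)\in\Z^2$ consider the disjoint cells
\[
Q_{i,j}=\{v\in\Z^2:\ 0\le\ell(v)-(i+j)m/2<m/4,\ \ 0\le r(v)-(i+2j)\kappa t<\kappa t\}.
\]
Discard vertices so that all cells have the same cardinality, at least $c\kappa tm$. Then the variables $X_{i,j}=t^{-1}\max_{v\in Q_{i,j}}(\w_v-2t)^+$ are i.i.d. The bound \eqref{eq:drift} applies to every displacement from $Q_{i,j}$ to $Q_{i+1,j}$ or $Q_{i,j+1}$.

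Let $T_n$ be the largest sum of the $X_{i,j}$ along an up-right path from $(1,1)$ to $(n,n)$. Travel from a fixed vertex of $Q_{0,1}$ to a fixed vertex of $Q_{n+1,n}$ through the maximizing vertices of the cells of this path, using $\w'$-geodesics in between. These vertices are independent of $\w'$. So Lemma~\ref{lem:corner}(a) and \eqref{eq:drift} give $t\,\E T_n\le2nC_*t$. By \ref{Q2},
\[
\int_0^\infty\P(X_{0,0}>x)^{2/3}x^{1/3}\,dx\le C .
\]
Once $\kappa p_1\le1$, we have $\P(X_{0,0}>2^{j-1})\ge c\kappa p_j$ for all $j\ge2$. Hence $\sum_{j\ge2}(4^jp_j)^{2/3}\le C\kappa^{-2/3}$ for large $t$, with $C$ independent of $\kappa$. Since $\kappa$ is arbitrary and $p_1\to0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Place each vertex $v$ at the site $(\lfloor\ell(v)/m\rfloor,\lfloor r(v)/t\rfloor)$. Give it class $j\ge1$ if $2^jt<\w_v\wedge M\le2^{j+1}t$. The expected number of vertices of class $j$ at a site is at most $Cp_j$. The sites of a sequence allowed in $Y^M_N$ lie, in order, on a polygon from $0$ to $0$ of length at most $CN$. By Lemmas~\ref{lem:sigma} and~\ref{lem:polygon}, for large $t$ in our sequence,
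\[
\limsup_{N\to\infty}Y_N^M/N\le C\Sigma^{3/4}t<t/4\qquad\text{almost surely},
\]
with $C$ independent of $M$. So \eqref{eq:overshoot} holds, and Proposition~\ref{prop:stages} contradicts Lemma~\ref{lem:rare}.
\end{proof}

\section{Inserting excursions into a long path}\label{sec:insert}

From here through Section~\ref{sec:high}, $d\ge2$ is arbitrary and \ref{A2} and \ref{A3} hold.

\subsection{Identifying vertices}
Recall that $\mu$ has mean zero.

\begin{lemma}\label{lem:lift}
Let $\phi:V\to V'$ be a map between finite sets, and let $(\w_v)_{v\in V}$ and $(\w'_{u})_{u\in V'}$ be i.i.d.\ with law $\mu$. For any nonempty family of sets $F\subset V$ and any real numbers $c_F$,
\[
\E\max_F\Bigl[c_F+\sum_{v\in F}\w_v\Bigr]\ge\E\max_F\Bigl[c_F+\sum_{u\in\phi(F)}\w'_{u}\Bigr].
\]
\end{lemma}

\begin{proof}
Pass from the left side to the right side one fiber $\phi^{-1}(u)$ at a time. Condition on the variables attached to the other fibers, and let $a_F$ be the value of $F$ without the contribution of this fiber. Let $a_0\ge-\infty$ be the largest $a_F$ among the sets that miss the fiber. Let $F^*$ maximize $a_F$ among the sets that meet it; if there is none, the step changes nothing. After the step the conditional mean is $\E\max(a_0,a_{F^*}+\w'_u)$. Before the step it is at least $\E\max\bigl(a_0,a_{F^*}+\sum_{v\in F^*\cap\phi^{-1}(u)}\w_v\bigr)$. By Jensen's inequality, deleting all but one term of this sum does not increase the mean.
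\end{proof}

\subsection{Bridges between slabs}
On the right side of Lemma~\ref{lem:lift}, a vertex that is used twice counts only once. We therefore need connections that tolerate overlap with another path.

\begin{lemma}\label{lem:bridge}
For each $\delta>0$ there is $\gamma>0$ such that the following holds for all large $S$. There are $b\in\Z^d_{\ge0}$, with $10S\le r(b)\le11S$ and $\ell(b)\le S/\gamma$, and an event $\cG$ with $\P(\cG)\ge1-e^{-\gamma S}$ that depends only on the weights in
\[
\mathcal R=\{0\le\ell<\ell(b),\ -S\le r\le12S\}.
\]
On $\cG$, for every path $\pi$ there is a path from $0$ to $b$, called a \emph{bridge}, that collects only vertices of $\mathcal R$ and whose weight, with the vertices collected by $\pi$ left out, is at least $f_+(b)-\delta S$.
\end{lemma}

\begin{proof}
Take $\zeta$ from Lemma~\ref{lem:corner}(b), with the sign $+$ and $\e=\delta/50$. Define the box $Q(u)=\{v:u\le v\le u+\zeta,\ v\ne u+\zeta\}$ and
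\[
T(u)=|L_{u,u+\zeta}-f_+(\zeta)|+\Bigl(\sum_{v\in Q(u)}|\w_v|-M\Bigr)^+ ,
\]
with $M$ so large that $\E T(u)\le2\e r(\zeta)$. Fix an integer $k\ge M/(\e r(\zeta))$, and let $o_i=\ell(\zeta)(ie_1+(k-i)e_2)$ for $1\le i\le k$. Put $b=j\zeta+k\ell(\zeta)(e_1+e_2)$, with $j$ chosen so that $jr(\zeta)$ and $r(b)$ both lie in $[10S,11S]$.

Route $i$ follows a fixed path from $0$ to $o_i$, then geodesics through the boxes $Q(o_i+l\zeta)$, $0\le l<j$, and then a fixed path to $b$. For large $S$ all these boxes and collected vertices lie in $\mathcal R$. Let $\cG$ be the event that, for every $i$, $\sum_lT(o_i+l\zeta)\le3\e jr(\zeta)$ and the sum of $|\w_v|+c_0$ over the two fixed paths is at most $\e S$. The fixed paths have bounded length, so the exponential moment of $\mu$ gives the bound on $\P(\cG)$.

For given $l$, points in the boxes of different routes are incomparable, so $\pi$ meets at most one of these $k$ boxes. Hence $\pi$ meets at most $j/k$ boxes of some route. A box contributes at least $f_+(\zeta)-T$ if $\pi$ misses it, and at least $f_+(\zeta)-T-M$ otherwise. The total loss relative to $f_+(b)$ is at most $3\e jr(\zeta)+Mj/k+\e S\le45\e S$.
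\end{proof}

\subsection{The insertion inequality}

\begin{proposition}\label{prop:insert}
For each $\e\in(0,1)$ there is $C_\e$ such that for all large $S$, all $x\in\cC_S$, all $z\in\Z^d_{\ge0}$, and both signs,
\[
\ell(x)\,\P\bigl(L^S_{0,z}\ge f_\pm(z)+\e S\bigr)\le C_\e\,(\ell(z)+S).
\]
\end{proposition}

\begin{proof}
Take the sign $+$. Write $n=\ell(x)$ and $p$ for the probability, and suppose that $np>C_\e(\ell(z)+S)$. Then $|r(z)|\le S$. Apply Lemma~\ref{lem:bridge} with $\delta=\e/4$ and set
\[
a=2b+z,\qquad\nu=\lfloor n/\ell(a)\rfloor,\qquad J=\lceil6/\e\rceil .
\]
Then $19S\le r(a)\le23S$. By taking $C_\e$ large we make $\nu p$ as large as we wish.

\smallskip
\emph{1.\ A periodic environment.} Give i.i.d.\ weights with law $\mu$ to the orbits $v+\Z a$, and regard them as a periodic field $\w'$ on $\Z^d$. On any slab $\{\rho\le r\le\rho+18S\}$ the field $\w'$ is i.i.d. Steps 1--4 take place in $\w'$. Since $x\in\cC_S$, with probability at least $\frac12$ the best path $\pi$ from $0$ to $x$ in $\{|r|\le S\}$ has weight at least $f(x)-S\ge f_+(x)-2S$.

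\smallskip
\emph{2.\ Most levels have bridges.} Call a level $i\in[0,n)$ \emph{good} if the translates of $\cG$ by $\pi_i$ and by $\pi_i-b$ both occur, and \emph{bad} otherwise. These events use weights in the slabs
\begin{equation}\label{eq:slabs}
\{-2S\le r\le13S\}\qquad\text{and}\qquad\{-13S\le r\le3S\},
\end{equation}
respectively. Consider the $k\ge1$ levels in $[0,n)$ that lie in one residue class modulo $\ell(b)$. There are at most $(\ell(b)+1)^{dk}$ possibilities for the positions of $\pi$ on these levels. For each possibility, the $k$ events of the first kind are independent, and so are those of the second kind. So, for either kind, the probability that at least $k/8$ of them fail along $\pi$ is at most $\bigl(2(\ell(b)+1)^de^{-\gamma S/8}\bigr)^k$. Summing over both kinds and all residues, we see that fewer than $n/4$ levels are bad, with probability tending to one as $S\to\infty$, uniformly in $x$ and $z$.

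In that case, as $\nu\ge3$, at most a third of the levels below $\nu\ell(a)$ are bad. So at least a third of the residue classes modulo $\ell(a)$ contain $\nu/2$ or more good levels. Hence there is a deterministic residue $\tau$ such that, with probability at least $\frac17$, $\pi$ has weight at least $f_+(x)-2S$ and at least $\nu/2$ good levels are congruent to $\tau$ modulo $\ell(a)$.

\smallskip
\emph{3.\ Excursions.} Say that a level $i\equiv\tau$ has an \emph{excursion} if some path from $\pi_i+b$ to $\pi_i+b+z$ of width at most $S$ has weight at least $f_+(z)+\e S$. Such a path lies in $\{8S\le r\le13S\}$, and the orbits of this slab miss $\{|r|\le S\}$.

The level of an orbit is well defined modulo $\ell(a)=2\ell(b)+\ell(z)$. For $i\equiv\tau$, the three regions
\[
\pi_i-b+\mathcal R,\qquad\pi_i+\mathcal R,\qquad\text{and the vertices an excursion can collect}
\]
have levels in the disjoint sets of residues
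\begin{equation}\label{eq:residues}
\tau+[-\ell(b),0),\qquad\tau+[0,\ell(b)),\qquad\tau+\ell(b)+[0,\ell(z)).
\end{equation}
Condition on the orbits that meet $\{|r|\le S\}$ or have level in one of the first two sets. This determines $\pi$ and the good levels $i\equiv\tau$. Given this information, the levels $i\equiv\tau$ have excursions independently, each with probability $p$. As $\nu p$ is large, with probability at least $\frac18$ the event of step 2 occurs and there are good levels $i_1<\dots<i_J$ with excursions.

\smallskip
\emph{4.\ The long path.} On this event, follow $\pi$ to $y=\pi_{i_1}$. Take a bridge to $y+b$, the excursion to $y+a-b$, and then the translate by $a$ of a bridge from $y-b$ to $y$. Continue from $y+a$ along $\pi+a$, and do the same at $\pi_{i_2}+a$, and so on. All bridges are chosen for the path $\pi$. We obtain a path from $0$ to $x+Ja$ of width at most $26JS$.

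We now sum $\w'$ over the \emph{set} of orbits that this path collects. Inserted pieces of different kinds use different orbits, by \eqref{eq:residues}. Pieces of the same kind, translated back next to $\pi$, occupy disjoint levels of one slab that meets each orbit at most once, so they too use different orbits. Excursions share no orbit with $\pi$. A bridge shares an orbit with $\pi$ only at a common vertex, because both lie in one of the slabs \eqref{eq:slabs}, and Lemma~\ref{lem:bridge} leaves such vertices out. So the sum is at least
\[
f_+(x)-2S+J\bigl(f_+(a)+\e S-2\delta S\bigr)\ge f_+(x+Ja)+S .
\]

\smallskip
\emph{5.\ Return to independent weights.} Apply Lemma~\ref{lem:lift} to the quotient map. The family consists of the collected sets of all paths from $0$ to $x+Ja$ of width at most $26JS$, with $c_F=-f_+(x+Ja)$, and the empty set, with $c_\emptyset=0$. We get
\[
\E\bigl[\bigl(L^{26JS}_{0,x+Ja}-f_+(x+Ja)\bigr)^+\bigr]\ge S/8 .
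\]
Since $J$ depends only on $\e$, this contradicts Proposition~\ref{prop:excess} for large $S$.
\end{proof}

Define $n(s)=\sup\{\ell(x):x\in\cC_s\}$, so that $|\cC_s|\le(n(s)+1)^d$.

\begin{corollary}\label{cor:subexp}
For large $s$, $cs\le n(s)\le e^{o(s)}$.
\end{corollary}

\begin{proof}
The lower bound follows from Markov's inequality for a straight path. For the upper bound, note that $f_\pm(e_i)<M_+$ for some sign and some $i$. Otherwise $f_\pm(\xi)=g(\xi)\le M_+$ would force $f_+=f_-=M_+\ell$. Choose $\rho>0$ with $p=\P(\w_0\ge f_\pm(e_i)+\rho)>0$. For small $\e$, the straight path with $k=\lceil\e s/\rho\rceil$ steps $e_i$ has width at most $s$. It has $W\ge f_\pm+\e s$ with probability at least $p^k$. Proposition~\ref{prop:insert} gives $n(s)\le C_\e(k+s)p^{-k}$ for large $s$, and $\e$ is arbitrary.
\end{proof}

\section{Extrapolating a large deviation}\label{sec:extra}

A long witness has weight near $f$ where the typical weight is much lower. The next result shows that such a deviation can be pushed a fixed fraction further at a comparable cost.

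\begin{proposition}\label{prop:extra}
There are $c_1,C_1>0$, depending only on $\mu$ and $d$, with the following property. Let $G$ be the maximum of $W$ over a nonempty family of paths from $0$ to $z$. Let $y\in\R$, $H\ge1$, and $a\ge C_1H$, and suppose that
\[
\P(G\ge y)\ge e^{-H},\qquad\P(G\le y-a)\ge\tfrac12,\qquad\E[(G-y)^+]\le a/4 .
\]
Then $\P(G\ge y+c_1a)\ge e^{-C_1H}$.
\end{proposition}

\begin{proof}
List the vertices collected by paths of the family in order of nondecreasing level. Let $\w^1$ be a field on these vertices with the law of $\w$ conditioned on $G\ge y$, and let $\pi$ be its maximizing path. Let $\nu_v$ be the conditional law of $\w^1_v$ given the earlier coordinates, and put $h_v=\Ent(\nu_v\,|\,\mu)$. By the chain rule, $\E\sum_vh_v\le H$.

Each further random choice at a vertex is made with new independent randomness. The \emph{past of $v$} consists of $\w^1$ and these choices at earlier vertices. Given its past, $\w^1_v$ still has law $\nu_v$.

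\smallskip
\emph{1.\ Locating the gain.} Draw $\w^0_v$ given $\w^1_v$ from the coupling of $\nu_v$ and $\mu$ in \ref{Q3}, selected measurably as in the usual tensorization argument \cite{GRST}. Then $\w^0$ is i.i.d.\ with law $\mu$. The variable $\beta_v=\w^1_v-\E[\w^0_v\,|\,\w^1]$ depends only on $\w^1_v$ and the past of $v$, and
\begin{equation}\label{eq:beta}
\E\sum_v\beta_v^2\wedge|\beta_v|\le CH .
\end{equation}
Since $G(\w^0)\ge\sum_{v\in\pi}\w^0_v$ and $\sum_{v\in\pi}\w^1_v\ge y$,
\[
\sum_{v\in\pi}\beta_v\ge\E\bigl[(y-G(\w^0))\wedge a\,\big|\,\w^1\bigr].
\]
The right side is at most $a$ and has mean at least $a/2-a/4$. Therefore
\begin{equation}\label{eq:gain}
\P\Bigl(\sum_{v\in\pi}\beta_v\ge a/8\Bigr)\ge\tfrac18 .
\end{equation}

\smallskip
\emph{2.\ Passing to weights that can be raised.} By \ref{A3} there are $\theta<\theta'<M_+$ with $p_0=\P(\w_0>\theta)<\vec p_c$. Call $v$ \emph{low} if $\w^1_v\le\theta$. A vertex that is not low is declared \emph{open} with probability $1\wedge(p_0/\nu_v(\theta,\infty))$, and \emph{exceptional} otherwise. Given its past, $v$ is open with probability at most $p_0$. It is exceptional with probability $(\nu_v(\theta,\infty)-p_0)^+$, which is at most $\sqrt{h_v}$ by Pinsker's inequality.

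Write $u\to v$ if $u\ne v$ and some path from $u$ to $v$ has all its interior vertices open. Set $b_u=\beta_u^+\wedge1$ and, for $v$ in our list or $v=z$,
\[
c_v=\sum_{u:\,u\to v}b_u .
\]
Then $c_v$ is determined by the past of $v$. By stochastic domination and \ref{Q4}, given everything up to and including $u$, the probability of $u\to v$ is at most $Ce^{-2\gamma\ell(v-u)}$ for some $\gamma>0$. The Cauchy--Schwarz inequality gives $c_v^2\le C\sum_{u\to v}b_u^2e^{\gamma\ell(v-u)}$. With \eqref{eq:beta} we obtain
\begin{equation}\label{eq:c}
\E\sum_vc_v^2\le C\,\E\sum_ub_u^2\le CH .
\end{equation}

Each $u\in\pi$ has $u\to v$ for the first later vertex $v$ of $\pi$ that is low, exceptional, or equal to $z$. Let $\Xi$ be the sum of $c_v\wedge1$ over the low vertices of $\pi$. Then
\[
\sum_{v\in\pi}\beta_v\le\Xi+\sum_v\beta_v^2\wedge|\beta_v|+\sum_vc_v^2+\sum_{v\text{ exceptional}}c_v+c_z .
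\]
The last four terms are nonnegative and each has mean at most $CH$. For the exceptional vertices this follows from $c_v\sqrt{h_v}\le c_v^2+h_v$. If $C_1$ is large, \eqref{eq:gain} and Markov's inequality give $\P(\Xi\ge a/16)\ge\frac1{16}$.

\smallskip
\emph{3.\ Raising the weights.} At each $v$, with probability $c_v\wedge1$, replace $\w^1_v$ by its maximum with an independent sample from $\mu$. Call the new field $\w^2$. Given steps 1 and 2, the number of low vertices of $\pi$ raised above $\theta'$ is a sum of independent Bernoulli variables with total mean $\P(\w_0>\theta')\,\Xi$. Each such vertex gains at least $\theta'-\theta$, and no weight decreases. By Chebyshev's inequality, for a suitable $c_1$ and large $C_1$,
\begin{equation}\label{eq:raised}
\P\bigl(G(\w^2)\ge y+c_1a\bigr)\ge\tfrac1{32}.
\end{equation}

Let $\rho=d\nu_v/d\mu$. Given the past of $v$, the maximum above has density at most $\rho+1$ with respect to $\mu$. So the conditional density $\tilde\rho$ of $\w^2_v$ satisfies $|\tilde\rho-1|\le2|\rho-1|+2c_v$. On $[0,\infty)$ the function $x\log x-x+1$ is comparable to $\psi(|x-1|)$, where $\psi(u)=u\log(1+u)$, and $\psi(2u+2c)\le16\psi(u)+16c^2$. Hence $\Ent(\tilde\rho\mu\,|\,\mu)\le C(h_v+c_v^2)$.

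By the chain rule, convexity of entropy, and \eqref{eq:c}, the law $Q$ of $\w^2$ has $\Ent(Q\,|\,\P)\le CH$. Every event $E$ satisfies $Q(E)\log(1/\P(E))\le\Ent(Q\,|\,\P)+\log2$. Together with \eqref{eq:raised}, this completes the proof.
\end{proof}

\section{Nonexistence of corners in higher dimensions}\label{sec:high}

Let $\eta=\min(c_1/6,1/32)$. By concatenation, every $z\in13\cC_s$ satisfies the hypothesis of Lemma~\ref{lem:boost} at scale $13s$ with $q=2^{-13}$. So we can fix an integer $\kappa\ge1$ with $2^{-\kappa}\le\eta/8$ and $|13\cC_s|\le|\cC_{2^\kappa s}|$ for all $s\ge1$. Set
\[
R(s)=2\,|\cC_{2^\kappa s}|\big/|\cC_{2^{-\kappa}s}|\ge2 .
\]
By Corollary~\ref{cor:subexp} these sets are finite and $\log R(s)=o(s)$.

\begin{lemma}\label{lem:heavy}
There is $C_2$ such that for every large $s$ there are a sign and a vector $z$ with $\ell(z)\le4n(s)$ and
\[
\P\bigl(L^s_{0,z}\ge f_\pm(z)+\eta s/2\bigr)\ge R(s)^{-C_2}.
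\]
\end{lemma}

\begin{proof}
Apply Section~\ref{sec:stages} with
\[
t=\eta s,\qquad A=\cC_{t/8},\qquad D=\cC_s-A-A .
\]
Then $A\subset D\subset B$ and $4B\subset12\cC_s-12\cC_s$. Ruzsa's triangle inequality \cite[Lemma~2.6]{TV} states that $|X|\,|Y-Z|\le|X+Y|\,|X+Z|$ for finite subsets of $\Z^d$. It gives $|4B|\le|13\cC_s|^2/|\cC_s|\le R(s)^2|A|$. In particular $\Gamma\le dR(s)^2$.

Since $|D|\le|\cC_s|^3=e^{o(s)}$, a union bound gives, for a small fixed $\gamma>0$ and all large $s$,
\[
\P(Y^M_N>Nt/4)\le\bigl(d\,|D|\,e^{-\gamma t/4}\,\E e^{\gamma\w_0^+}\bigr)^N\le2^{-N}.
\]
So \eqref{eq:overshoot} holds. By Proposition~\ref{prop:stages}, a witness of one of three types (heavy for $f_+$, heavy for $f_-$, or long) starts in $B$ with probability at least $R(s)^{-C}$. Apply Lemma~\ref{lem:ends} to that type, with $U=B$ and $V=B+D'$. Here $|U-A|\le|4B|$ and $|V+A|\le d|4B|$, so only a further power of $R(s)$ is lost. The resulting $z\in D'+A+A$ has $\ell(z)\le3n(s)+1$. For a heavy type this proves the lemma.

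For the long type we obtain $\P(L^s_{0,z}\ge f(z)-2t)\ge R(s)^{-C}$ with $z\in(D'\setminus D)+A+A$. By the definition of $D$, $z\notin\cC_s$. Thus $\P(L^s_{0,z}<f(z)-s)>\frac12$. Also, by Proposition~\ref{prop:excess},
\[
\E[(L^s_{0,z}-f(z)+2t)^+]\le2t+o(s)\le s/8 .
\]
Proposition~\ref{prop:extra} therefore applies with $G=L^s_{0,z}$, $y=f(z)-2t$, $a=s/2$, and $H=C\log R(s)=o(s)$. Since $y+c_1a\ge f(z)+t$, the lemma follows from \eqref{eq:min}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Lemma~\ref{lem:heavy} and Proposition~\ref{prop:excess} imply that $R(s)\to\infty$. Fix an integer $k>\kappa$. Apply Proposition~\ref{prop:insert} to the vector $z$ of Lemma~\ref{lem:heavy}, with $S=2^ks$ and $\e=2^{-k-1}\eta$. Since $n(s)\ge cs$ and $R(s)\to\infty$, for all large $s$,
\[
n(2^ks)\le C_\e\bigl(4n(s)+2^ks\bigr)R(s)^{C_2}\le n(s)\,\bigl(R(s)/2\bigr)^{C_2+1}.
\]
The exponent does not depend on $k$. Put $N_j=\log n(2^j)$ and $V_j=\log|\cC_{2^j}|$. For large $j$ both sequences are nonnegative and nondecreasing, $V_j\le d(N_j+1)$, and
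\[
N_{j+k}-N_j\le(C_2+1)(V_{j+\kappa}-V_{j-\kappa}).
\]
Sum over $j$ from a fixed large value up to $J$. Both sides telescope, and we get
\[
(k-\kappa)N_{J+\kappa}-O(1)\le2\kappa(C_2+1)V_{J+\kappa}\le2\kappa d\,(C_2+1)(N_{J+\kappa}+1).
\]
Since $N_J\to\infty$, it follows that $k-\kappa\le2\kappa d(C_2+1)$. But $k$ was arbitrary. So $g$ has no corner at $\xi$.
\end{proof}

\section{Remarks on the proof}\label{sec:remarks}

\subsection{The assumptions in higher dimensions}
One expects \ref{A1} to suffice in every dimension. Sections~\ref{sec:slab} and~\ref{sec:stages} need nothing more. Section~\ref{sec:insert} and the verification of \eqref{eq:overshoot} in Lemma~\ref{lem:heavy} use only an exponential moment. The full strength of \ref{A2} and \ref{A3} enters in Proposition~\ref{prop:extra}. Some restriction is natural there: if the weight $M_+$ percolates, a passage time can sit at its largest possible value, beyond which nothing can be gained. For $d\ge3$ we leave open the case of tails that violate \ref{A2} and the case of an atom at $M_+$ of mass at least $\vec p_c$.

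\subsection{Rates}
Lemma~\ref{lem:corner}(b) comes with no rate, and both proofs are by contradiction. We obtain no modulus of continuity for $\nabla g$.

\appendix
\section{Greedy polygons}\label{app:polygon}

The proof below inserts points in decreasing order of weight, as in the upper bound of \cite{BSV}. Sharp results of this kind for undirected paths and lattice animals are in \cite{BSV2}. We include the form that we need.

Suppose that each site of $\Z^2$ carries finitely many points. Independently, each point receives either no class or a class in $\{1,\dots,J\}$. Assume that the expected number of points of class $j$ at each site is at most $p_j>0$, and let $\Sigma=\sum_{j\le J}(4^jp_j)^{2/3}$. A \emph{polygon} $P$ is a finite sequence of distinct points that have classes. Its length $|P|$ is the Euclidean length of the route from $0$ through their sites and back to $0$. Let $M_j$ be its number of points of class $j$.

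\begin{lemma}\label{lem:polygon}
There are universal constants $c,C$ such that, if $\Sigma\le c$, then almost surely
\[
\sup_P\Bigl(\sum_j2^jM_j-C\Sigma^{3/4}|P|\Bigr)<\infty .
\]
\end{lemma}

\begin{proof}
For $\alpha\in(0,1]$, $\lambda>0$, and a unit vector $e$, let
\[
I=\sum_{y\in\Z^2}\exp\{-\alpha|y|-\lambda(|y|-e\cdot y)\}.
\]
If the exponent is at least $-u$, then the components of $y$ along and across $e$ are at most $u/\alpha$ and $u\sqrt{2/(\alpha\lambda)}$ in absolute value. Counting lattice points gives $I\le C\alpha^{-1}(1+(\alpha\lambda)^{-1/2})$. Choose
\[
\lambda_j=2^{-j}\Sigma^{3/4},\qquad\alpha_j=A\bigl(p_j+p_j^{2/3}\lambda_j^{-1/3}\bigr).
\]
For a large universal $A$ and small $c$, we have $\sum_j2^j\alpha_j\le2A\Sigma^{3/4}\le1$, and the sums $I_j$ with these parameters satisfy $\exp(2)\,p_jI_j\le\frac12$ for every unit vector.

Let $P_j$ be obtained from $P$ by keeping the points of class at least $j$, and let $N_j$ be their number. Thus $P_{J+1}$ is a single edge from $0$ to $0$. Put $\delta_j=|P_j|-|P_{j+1}|\ge0$ and
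\[
Z_k=\sum\exp\sum_{j=k}^J\bigl(2M_j-\alpha_j|P_j|-\lambda_j\delta_j-N_{j+1}-1\bigr),
\]
where the outer sum is over the polygons whose classes are all at least $k$.

We claim that $\E Z_k\le1$. The expected number of polygons with prescribed sites and classes is at most $\prod_jp_j^{M_j}$. Suppose that $M$ sites are inserted into an edge of $P_{j+1}$ with direction $e$, which is arbitrary if the edge has length zero. If the new steps are $y_0,\dots,y_M$, the length grows by $\sum_i(|y_i|-e\cdot y_i)$. Drop the factor belonging to the last step and sum freely over the others. The edge then contributes at most $\sum_{M\ge0}(\exp(2)\,p_jI_j)^M\le2$. There are $N_{j+1}+1$ edges, and the factor $\exp(-N_{j+1}-1)$ compensates for their contributions. Summing over $P_k,P_{k+1},\dots,P_J$ in turn proves the claim.

Hence each $Z_k$ is almost surely finite, and every polygon satisfies
\[
2N_k\le\sum_{j\ge k}\bigl(\alpha_j|P|+\lambda_j\delta_j+N_{j+1}+1\bigr)+\log Z_k .
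\]
Multiply by $2^k$, sum over $k$, and put $U=\sum_k2^kN_k$. Since $\sum_j\delta_j=|P|$ and $2\sum_j2^jN_{j+1}\le U$, we get
\[
2U\le(4A+2)\Sigma^{3/4}|P|+U+Z,
\]
where $Z<\infty$ does not depend on $P$. Finally, $\sum_j2^jM_j\le U$.
\end{proof}

\end{document}
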